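\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemma}[Prop]{Lemma}

\title{On steady Euler flows whose streamlines are level orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A steady incompressible Euler flow is called localizable when its pressure, or equivalently its speed, is constant along every streamline. The problem of finding these flows in dimension three goes back to the work of Gilbarg and Prim in the 1940s, and in 2019 Gavrilov raised the question of whether they all have an axial or helical symmetry. We exhibit an explicit two-parameter family of local flows with curved streamlines and no continuous symmetry, and we prove that, away from the critical points of the pressure, there is no other exception. As a consequence, every smooth localizable flow of finite energy on $\R^3$ is made of axisymmetric pieces. The proofs rest on the fact that the streamlines move from one isobaric surface to the next by an inverse curvature flow with a binormal drift.
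\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^3$ be an open set, and $(u,p)$ a $C^\infty$ solution on $\Omega$ of the steady Euler equations
\[
(u\cdot\nabla)u=-\nabla p,\qquad \diver u=0.
\]
The fluid particles obey Newton's equation with potential $p$. The flow is called \emph{localizable} when $u\cdot\nabla p=0$. In the terminology of Bolle, Mazzucchelli, and Venturelli \cite{BMV}, this means that every particle follows a level orbit of $p$. By Bernoulli's law, it also means that $|u|$ is constant on every streamline. In this case $\tilde u=\chi(p)u$ is again a localizable flow for any smooth function $\chi$, with $d\tilde p=\chi(p)^2dp$. When $\chi$ has no zeros, we say that the two flows are \emph{equivalent}.

These flows have come up in three contexts. Gilbarg \cite{Gi} and Prim \cite{Pr} identified them as the flows that are not determined, up to a constant factor, by their streamlines. Finding them is known as the Gilbarg problem \cite{RS,SR}. In plasma physics they are the isodynamic equilibria of Palumbo \cite{Pa}. Finally, Gavrilov \cite{Ga1} obtained the first smooth compactly supported steady flows on $\R^3$ by taking for $\chi$ a cutoff function.

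We say that a Killing vector field $K$ of $\R^3$ \emph{preserves} a flow when $[K,u]=0$ and $Kp=0$. The flow is \emph{axisymmetric} or \emph{helical} if such a $K\neq0$ generates rotations or screw motions respectively. The basic examples of localizable flows have these symmetries: they are the flows along helices on coaxial cylinders, the rings of \cite{Pa,Ga1,CLV}, and their helical analogues \cite{Sc,Ga2}. Gavrilov \cite[Section~5.2]{Ga2} raised the question of whether non-symmetric examples exist. Rovenski and Sharafutdinov \cite{RoS} single out the consistency of the overdetermined system, in the absence of symmetry, as the main problem in the subject.

Where $p$ is constant the particles move on straight lines. We refer to \cite{Ov} for this case, and work on the open set $\reg(p):=\{\nabla p\neq0\}$. Our first theorem answers Gavrilov's question. Fix $\mu>0$ and $w_3\in\R$, and let $(e_1,e_2,e_3)(\sigma)$ be the Frenet frame of a curve with arclength $\sigma$, curvature $\mu$, and torsion $\sigma$, i.e.
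\[
\partial_\sigma e_1=\mu e_2,\qquad \partial_\sigma e_2=-\mu e_1+\sigma e_3,\qquad \partial_\sigma e_3=-\sigma e_2.
\]
We set
\[
X(\sigma,w_1,w_2):=w_1(\sigma e_1+\mu e_3)+\frac{w_2}{\mu}\,e_1+w_3\int_0^\sigma e_3 .
\]

\begin{MainThm}\label{t:ruled}
The map $X$ is a local diffeomorphism on $\{w_2\neq0\}$. On the image of any open subset where it is injective, the formulas
\[
u\circ X=w_1e_1+w_2e_2+w_3e_3,\qquad p\circ X=\tfrac12w_2^2
\]
define an analytic localizable flow with $\nabla p\neq0$. No non-zero Killing field preserves this flow, even locally.
\end{MainThm}

We call these flows \emph{ruled}, since their isobaric surfaces are ruled by the $w_1$-lines. Our second theorem shows that they are the only non-symmetric solutions of the Gilbarg problem with curved streamlines. It requires neither analyticity nor any boundary condition.

\begin{MainThm}\label{t:classification}
For a smooth localizable flow on a connected open set where $\nabla p\neq0$, exactly one of the following holds.
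\begin{itemize}
\item[(i)] The flow is axisymmetric or helical, and $|u|$ is locally a function of $p$.
\item[(ii)] Near every point, up to a rigid motion, the flow is equivalent to a ruled flow.
\end{itemize}
\end{MainThm}

For the symmetric flows in (i), whose construction reduces to ordinary differential equations, see \cite{Sc,Ga2,RoS}. Under global assumptions, only the axisymmetric ones survive.

\begin{MainThm}\label{t:global}
Let $(u,p)$ be a smooth localizable flow on $\Omega$.
\begin{itemize}
\item[(i)] If $\Omega=\R^3$ and $u\in L^2$, then $u$ vanishes outside the closure of $\reg(p)$. Each connected component of $\reg(p)$ is a domain of revolution on which the flow is axisymmetric.
\item[(ii)] Let $\Sigma$ be a compact connected component of a level set of the Bernoulli function $p+\frac12|u|^2$, on which $u$ has no zeros. Then $\Sigma\subset\reg(p)$, and the flow is axisymmetric on the connected component of $\reg(p)$ containing $\Sigma$.
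\end{itemize}
\end{MainThm}

Our starting point is the idea of \cite{BMV} that level orbits filling a planar region evolve by the inverse curvature flow, which very few complete curves can do. In space the same evolution holds up to a drift along the binormal. Inside an isobaric surface, instead, the streamlines evolve by the binormal flow, as is known from the work of Rogers and Schief \cite{RS,SR,Sc}. The two evolutions are compatible only if a certain sum of squares $Q$, built from curvature, torsion, and drift, is a polynomial of degree at most two in the arclength. This allows us to prolong a short arc of streamline to infinity, and to look for obstructions there, as in \cite{BMV}. It turns out that a constant $Q$ gives the symmetric flows, and a non-constant one gives the ruled flows.

The closest earlier result is due to Peralta-Salas and Slobodeanu \cite{PS}, who completed and extended an argument of Palumbo and Balzano. They proved that an analytic localizable flow in a smooth bounded domain is axisymmetric if the boundary components are regular level surfaces of the Bernoulli function. They also showed that the section of the domain is bounded by convex curves, a matter that we do not address. In their setting compactness forces $|u|$ to be a function of $p$, and under this condition our Lemma~\ref{l:Q} corresponds to an identity in Step~2 of their proof. Theorem~\ref{t:global}(ii) removes the analyticity from their symmetry statement. In particular, a smooth isodynamic equilibrium in a solid torus is axisymmetric if the complement of its magnetic axis is foliated by compact regular level surfaces of the plasma pressure. Without the isodynamic condition this is false, by the recent counterexamples to Grad's conjecture \cite{GLT,La}. Planar localizable flows were classified by Sharafutdinov \cite{Sh}, and smooth compactly supported flows that are not localizable were constructed by Enciso and Fern\'andez \cite{EF}.

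\subsection{Organization of the paper}
In Section~\ref{s:flow} we derive the evolution equations of the streamlines, and study the constraint that the inverse curvature flow puts on the isobaric surfaces (Propositions~\ref{p:convex}, \ref{p:constant}, and~\ref{p:quadratic}). In Section~\ref{s:localizable} we combine these results with the evolution across the isobaric surfaces, and prove Theorems~\ref{t:ruled}, \ref{t:classification}, and~\ref{t:global}.

\section{The inverse curvature flow of the streamlines}\label{s:flow}

\subsection{The PDE}\label{ss:PDE}
Let $(u,p)$ be a localizable flow. On $\reg(p)$ the velocity does not vanish, and we set
\[
T:=u/|u|,\qquad c:=|u|^{-2},\qquad t:=-p.
\]
We have $Tc=0$ and $\diver T=0$. The streamlines have curvature $\kappa>0$, torsion $\tau$, and Frenet frame $(T,N,B)$, and the Euler equation reads $\kappa N=c\nabla t$. We denote the derivative along $T$ by a prime, and define
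\[
W:=\frac N\kappa,\qquad Y:=\kappa B,\qquad n:=\kappa^2,\qquad v:=2\tau,\qquad y:=\frac{n'}n,\qquad\beta:=\frac{Yc}c.
\]

\begin{Lemma}\label{l:brackets}
There are smooth functions $z,b,A$ on $\reg(p)$ such that
\begin{equation}\label{e:brackets}
[T,Y]=0,\qquad [T,W]=-T+\frac zn\,Y,\qquad [Y,W]=-bT-AY-\beta W.
\end{equation}
\end{Lemma}

\begin{proof}
Since $Tt=Yt=0$ and $Wt=1/c$, we obtain the three $W$-components by applying the brackets to $t$. Any vector field $Z$ orthogonal to $T$ satisfies $\langle[T,Z],T\rangle=-\kappa\langle Z,N\rangle$, which gives the first two $T$-components. Finally, the frame $(T,W,Y)$ has unit volume and $\diver T=0$. Hence the $Y$-component of $[T,Y]$ is opposite to the $W$-component of $[T,W]$, which is zero.
\end{proof}

We can therefore complete $t$ to local coordinates $(s,a,t)$ such that $\partial_s=T$ and $\partial_a=Y$. By a \emph{box} we mean a product of open intervals in such coordinates. The functions $c$ and $\beta$ do not depend on $s$. Since $\partial_t$ commutes with $T$ and $Y$, we have
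\begin{equation}\label{e:PDE}
\partial_t=cW+\alpha Y+fT,\qquad\text{with}\quad f'=c,\quad f_a=cb,\quad \alpha'=-cz/n.
\end{equation}
Up to the choice of the time parameter and a reparametrization of the curves, this is the inverse curvature flow with a binormal drift $\alpha Y$. The identity $f'=c$ is the counterpart of the exponential law for the length element in \cite{BMV}.

\begin{Lemma}\label{l:evolution}
Set $2h:=y'+\frac12y^2-\frac12v^2$. We have $z=v+b$, $nA=n-y'+vz$, and
\begin{gather}
n_a=-(nv)',\qquad v_a=(2h+n)',\label{e:DaRios}\\
Wn=2n-y'+\tfrac12y^2-\tfrac12v^2+2vz,\label{e:Wn}\\
Wv=-\Big(\frac{2\beta+v'+yv}{n}\Big)'-2b-\frac{2zh}{n}.\label{e:Wv}
\end{gather}
\end{Lemma}

\begin{proof}
Let $\rho:=1/\kappa$, $g_1:=\langle\nabla_YN,B\rangle$, and $g_2:=\langle\nabla_WN,B\rangle$. The Frenet equations and the first two brackets in \eqref{e:brackets} give
\[
\nabla_YT=-\kappa\tau N+\kappa'B,\qquad \nabla_WT=\rho'N+\rho(\tau-z)B.
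\]
The components of $[Y,W]=\nabla_YW-\nabla_WY$ then yield
\[
b=z-2\tau,\qquad \rho_a+\kappa g_2=-\beta\rho,\qquad nA=\kappa\,W\kappa-g_1.
\]
We now use the flatness of $\R^3$. By applying $[\nabla_T,\nabla_Y]=0$ to $T$ and $N$, we get
\[
\kappa_a=-2\kappa'\tau-\kappa\tau',\qquad g_1=\kappa''/\kappa-\tau^2=h,\qquad \tau_a=h'+\kappa\kappa'.
\]
By applying $[\nabla_T,\nabla_W]=-\nabla_T+\frac zn\nabla_Y$ to $T$ and $N$, we get
\[
W\kappa=\kappa+\rho''-\rho\tau^2+2\rho\tau z,\qquad W\tau=g_2'-b-zh/n.
\]
The lemma follows, since $\rho''/\rho=\frac14y^2-\frac12y'$ and $2g_2=-(2\beta+v'+yv)/n$.
\end{proof}

Equations~\eqref{e:DaRios} are the classical Da Rios equations of the binormal flow. The presence of the inverse curvature flow imposes a constraint on their solutions. We set
\[
M:=y^2+z^2,\qquad Q:=M+n,\qquad q:=\tfrac12Q''.
\]

\begin{Lemma}\label{l:Q}
We have $b'=\beta$ and $Q'=\beta b-b_a$. In particular, $Q$ is a polynomial in $s$ of degree at most two, and $2q=\beta^2-\beta_a$.
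\end{Lemma}

\begin{proof}
The Jacobi identity $[T,[Y,W]]=[Y,[T,W]]$ gives $b'=\beta$ and
\[
nA'+\beta z+n(z/n)_a=0.
\]
By Lemma~\ref{l:evolution},
\begin{align*}
nA'&=(vz)'-y''-yvz+yy',\\
n(z/n)_a&=b_a+y''+yy'-vv'+n'+zv'+yvz.
\end{align*}
After substituting $v'=z'-\beta$, the identity becomes $2yy'+2zz'+n'+b_a-\beta b=0$.
\end{proof}

The next three statements, whose proofs are in Section~\ref{ss:proofs}, describe the solutions of this constrained system.

\begin{Prop}\label{p:convex}
We have $q\geq0$, and $Q'=0$ wherever $q=0$.
\end{Prop}

\begin{Prop}\label{p:constant}
On any open set where $Q'\equiv0$ and $y\neq0$, there is a smooth function $V$ such that
\begin{equation}\label{e:V}
y'=z^2-\tfrac12Vz-\tfrac12n,\qquad z'=(\tfrac12V-z)y,\qquad V'=\beta.
\end{equation}
\end{Prop}

\begin{Prop}\label{p:quadratic}
Any non-empty open subset of $\{q>0\}$ contains a box on which one of the following holds.
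\begin{itemize}
\item[(i)] $M'=0$.
\item[(ii)] $v'=0$ and $y'=-n/2$.
\item[(iii)] The functions $n$ and $z$ are rational in $s$, with monic denominators and with coefficients that are smooth in $(a,t)$. As $s\to\infty$ we have $z=z_1s+O(1)$ with $z_1\neq0$, and either $n=n_2s^2+O(s)$ with $n_2>0$, or $n=n_0+O(s^{-2})$ with $n_0>0$.
\end{itemize}
\end{Prop}

\subsection{Rescaled solutions}\label{ss:rescaled}
On a box, we replace $(s,a)$ by $x:=f$ and $r:=\int c^2\,da$, so that $\partial_x=c^{-1}\partial_s$ and $\partial_r=c^{-2}(\partial_a-b\,\partial_s)$. We divide $y,z,V$ by $c$, and $n,M,Q,\beta$ by $c^2$. \emph{Until the end of Section~\ref{s:flow}, these letters denote the rescaled functions, a prime denotes $\partial_x$, a dot denotes $\partial_r$, and $q=\frac12Q''$.} The three propositions keep the same form, provided we write $v'=0$ as $z'=\beta$.

With $j:=nz$, Equations~\eqref{e:DaRios} and Lemma~\ref{l:Q} become
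\begin{equation}\label{e:system}
\begin{gathered}
n'=ny,\qquad \dot n=-\beta n-j',\qquad \dot z=\big(y'-\tfrac12y^2-\tfrac32z^2\big)',\\
y^2+z^2+n=Q,\qquad Q''=-\beta^2-\dot\beta,\qquad\beta'=0.
\end{gathered}
\end{equation}
We introduce the complex functions $\zeta:=y+iz$ and
\[
E=E_1+iE_2:=\zeta'+iz\zeta=(y'-z^2)+i(z'+yz).
\]
They satisfy
\begin{equation}\label{e:zeta}
(n\zeta)'=n(E+M),\qquad \dot\zeta=i\big(E-\tfrac12M\big)'=i\big(\zeta'+\tfrac12\zeta^2-M\big)'.
\end{equation}
Since $M'$ is the real part of $2\bar\zeta E$, we can define real functions $k,S,R,L,\Gamma$ by
\begin{gather*}
2\bar\zeta E=M'+ik,\qquad S:=k+j,\qquad R:=\dot Q+\beta Q,\\
L:=\dot S-\beta j+2\beta S,\qquad \Gamma:=4|E|^2+2QM-M^2=4|E|^2+Q^2-n^2 .
\end{gather*}

\begin{Lemma}\label{l:identities}
We have $\dot M=-k'$ and
\begin{gather}
\dot k=\big(M''-4|E|^2-\tfrac12M^2\big)',\label{e:momentum}\\
S'=\beta M-R,\qquad L'=Q''n-\ddot Q-2\beta\dot Q,\qquad \Gamma'=MQ'-L+2\beta k,\label{e:ODE}\\
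Q'\Gamma=M(L+2QQ')+2Q''M'-2Rk.\label{e:constraint}
\end{gather}
\end{Lemma}

\begin{proof}
By \eqref{e:zeta}, there is locally a function $\theta$ with $\theta'=z$ and $\dot\theta=E_1-\frac12M$. The function $\phi:=\zeta e^{i\theta}$ satisfies $\phi'=Ee^{i\theta}$ and $\dot\phi=i\phi''-\frac i2|\phi|^2\phi$. As $M=|\phi|^2$ and $k=2\,\mathrm{Im}(\bar\phi\phi')$, the identities $\dot M=-k'$ and \eqref{e:momentum} are the conservation of mass and momentum for this Schr\"odinger equation.

It follows that $S'=-\dot Q-\beta n=\beta M-R$, and then that $L'=-\ddot Q-2\beta\dot Q-(\dot\beta+\beta^2)n$. From \eqref{e:system} we obtain $\dot j+\beta j=(nE_1)'-nM'$, where $nE_1=n''-nM$. We add this to \eqref{e:momentum} and use $Q'''=0$, to get
\[
L-2\beta k=\dot S+\beta j=-(4|E|^2)'-MM'-n'M-2nM'=MQ'-\Gamma'.
\]
This proves \eqref{e:ODE}.

Finally, $\omega:=2\bar\zeta E=Q'+iS-n\zeta$ has derivative $\omega'=Q''+iS'-n(E+M)$, and $\mathrm{Re}(\bar\omega E)=2y|E|^2$. By differentiating $4|E|^2M=|\omega|^2$, we find
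\[
4|E|^2Q'+M\big((4|E|^2)'+2nM'\big)=2Q''M'+2kS'.
\]
The factor multiplying $M$ equals $\Gamma'-2MQ'$, so \eqref{e:constraint} follows from \eqref{e:ODE}.
\end{proof}

\subsection{Poles}\label{ss:poles}
We will need the behavior of the solutions near their complex singularities. The computation is formal, in the manner of the Painlev\'e test \cite{WTC}. Let $\mathbb F$ be an algebraically closed field of characteristic zero with a derivation, denoted by a dot. Let $\beta,x_0\in\mathbb F$ and $Q\in\mathbb F[x]$. On the field of Puiseux series in $\xi=x-x_0$ over $\mathbb F$, the prime is $d/d\xi$, and the dot acts termwise with $\dot\xi=-\dot x_0$. The identities of Lemma~\ref{l:identities} are polynomial consequences of \eqref{e:system} and its derivatives, where $\bar\zeta$ stands for $y-iz$ and $|E|^2$ for $E_1^2+E_2^2$. They therefore hold for formal solutions as well. We define the polynomial
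\[
P:=3(Q')^2+3QQ''-\ddot Q-2\beta\dot Q.
\]

\begin{Lemma}\label{l:poles}
Let $n\neq0$, $y$, $z$ be Puiseux series solving \eqref{e:system}. Then they are Laurent series. If $n$ has a pole, then
\begin{gather}
n=-\frac4{\xi^2}+O(1),\qquad z=\dot x_0+\beta\xi+O(\xi^2),\label{e:pole1}\\
L+2QQ'=\frac{4Q''}\xi+2R(x_0)\dot x_0+O(\xi),\label{e:pole2}\\
\ddot x_0+\tfrac12\beta\dot x_0+\tfrac34Q'(x_0)=0,\qquad 2\dot Q'(x_0)\,\dot x_0=P(x_0).\label{e:pole3}
\end{gather}
\end{Lemma}

\begin{proof}
Let $\nu$ be the order of $n$, so that $y=\nu/\xi+\cdots$. If $\nu<-2$, then $z$ has order $\nu/2$ and $j'$ has order $\frac32\nu-1<\nu-1$, contrary to $\dot n=-\beta n-j'$. Therefore $\nu\geq-2$, and $\zeta_\pm:=y\pm iz=\lambda_\pm/\xi+\cdots$ with $\lambda_++\lambda_-=2\nu$. By \eqref{e:zeta},
\begin{equation}\label{e:Burgers}
\mp i\dot\zeta_\pm=\big(\zeta_\pm'+\tfrac12\zeta_\pm^2-\zeta_+\zeta_-\big)'.
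\end{equation}
The coefficients of $\xi^{-3}$ give $\lambda_\pm(\lambda_\pm-2\lambda_\mp-2)=0$. Thus $(\lambda_+,\lambda_-)$ is one of $(0,0)$, $(2,0)$, $(0,2)$, $(-2,-2)$.

Suppose that $\epsilon>-1$ is the least non-integer exponent occurring in $\zeta_+$ or $\zeta_-$, with coefficients $d_\pm$. The coefficients of $\xi^{\epsilon-2}$ in \eqref{e:Burgers} give
\[
(\epsilon+\lambda_\pm-\lambda_\mp)d_\pm-\lambda_\pm d_\mp=0.
\]
This system has determinant $\epsilon^2$ or $\epsilon^2-4$, so $d_\pm=0$, a contradiction. Hence all exponents are integers.

If $n$ has a pole, then $\lambda_\pm=-2$ and $z=z_0+z_1\xi+\cdots$ is regular. Since $y^2+n$ is regular as well and $y=n'/n$, we find
\[
n=-4\xi^{-2}+n_0+n_1\xi+\cdots,\qquad y=-2\xi^{-1}-\tfrac12n_0\xi-\tfrac34n_1\xi^2+\cdots.
\]
The coefficients of $\xi^{-3}$ and $\xi^{-2}$ in $\dot n=-\beta n-j'$ give $z_0=\dot x_0$ and $z_1=\beta$. The coefficient of $\xi$ in $Q=y^2+z^2+n$ gives $Q'(x_0)=4n_1+2\beta z_0$. The constant term in the equation for $\dot z$ gives $\dot z_0=-3n_1-2\beta z_0$. This proves \eqref{e:pole1} and the first equation in \eqref{e:pole3}.

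Write $M=4\xi^{-2}+M_0+O(\xi)$ and $\Lambda:=L+2QQ'$. By \eqref{e:ODE}, $\Lambda'=P-(Q')^2-Q''M$. Together with $\dot M=-k'$ and the equation for $\Gamma'$, this gives
\begin{gather*}
k=4z_0\xi^{-2}+O(1),\qquad \Gamma=-(4Q'+8\beta z_0)\xi^{-1}+O(1),\\
\Lambda=4Q''\xi^{-1}+\Lambda_0+\big(P-(Q')^2-Q''M_0\big)\xi+O(\xi^2),
\end{gather*}
where the polynomials are evaluated at $x_0$. The coefficients of $\xi^{-2}$ and $\xi^{-1}$ in \eqref{e:constraint} now read
\[
0=4\Lambda_0-8Rz_0,\qquad -4(Q')^2-8\beta Q'z_0=4P-4(Q')^2-8R'z_0 .
\]
Since $R'=\dot Q'+\beta Q'$, these are the two remaining claims.
\end{proof}

\subsection{Proofs of the propositions}\label{ss:proofs}

\begin{proof}[Proof of Proposition~\ref{p:convex}]
Consider an arc of streamline on which $Q'\neq0$, and let $I\subset\R$ be the maximal interval containing it on which the polynomial $Q'$ has no zeros. The identity $Q'+iS=2\bar\zeta E+n\zeta$ and its conjugate imply
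\[
E=\frac{(\Gamma-Q^2)\zeta+n(Q'+iS)}{2(Q'-iS)}.
\]
With this expression, and with $M=Q-n$ and $k=S-nz$, the equations $n'=ny$, $\zeta'=E-iz\zeta$, and \eqref{e:ODE} form an ODE for $(n,\zeta,S,L,\Gamma)$ that is real analytic on $I\times\R^6$. Along the maximal solution, $n$ remains positive, and $n+|\zeta|^2=Q$ persists by analyticity. Hence $n$ and $\zeta$ are bounded on bounded intervals. By \eqref{e:ODE}, so are $S$, $L$, and $\Gamma$. The solution therefore exists on all of $I$, and $Q>0$ on $I$. If we had $q\leq0$, the polynomial $Q$ would be unbounded from below on $I$. Thus $q>0$ on every streamline on which $Q$ is not constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:constant}]
Since $\bar\zeta(2E+n)=Q'+i(k-j)$, the function $V:=(k-j)/M$ satisfies $2E=iV\zeta-n$. This gives the first two equations in \eqref{e:V}, and also $2j'=Vn'=-VM'$. By differentiating $S=MV+2j$, we obtain $S'=MV'$, that is,
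\[
V'=\beta-R/M.
\]
The function $R$ does not depend on $x$, and we must show that it vanishes. Assume that $R\neq0$ on an open set. By \eqref{e:constraint} and \eqref{e:ODE}, the function $\ell:=k/M=L/(2R)$ is affine in $x$. We set $g:=j/M$, so that $V=\ell-g$ and $S=(\ell+g)M$. The identities $2j'=-VM'$ and $(n')^2+j^2=n^2M$ become
\begin{equation}\label{e:g}
(\ell+g)M'=-2g'M,\qquad (M')^2+g^2M^2=(Q-M)^2M.
\end{equation}
Moreover, $4|E|^2=VS+n^2$ and $M''=\frac12Vj+\frac12n^2-nM$. Hence \eqref{e:momentum} and $\dot M=-k'$ give $2M(\dot\ell+\ell\ell')=\big(Mg(\ell+g)\big)'$. By \eqref{e:g}, this simplifies to
\begin{equation}\label{e:lg}
(\ell g)'=2(\dot\ell+\ell\ell').
\end{equation}
Recall that $M'=-ny\neq0$ and $R/M=\beta-\ell'+g'$. After shrinking the open set, we are in one of three cases.

If $\ell\equiv0$, then $C:=g^2M$ does not depend on $x$ by \eqref{e:g}, and $S^2=CM$. We have $C\neq0$, for otherwise $\beta M=R$. By squaring $2SS'=CM'$, we get
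\[
4(\beta M-R)^2=C\big((Q-M)^2-C\big).
\]
As $M$ is not constant, this is an identity between polynomials in $M$. But it fails at $M=Q$.

If $\ell'\equiv0$ and $\ell\neq0$, then $g$ is affine by \eqref{e:lg}. Hence $M'=0$, which is false.

If $\ell'\neq0$, let $x_1$ be the zero of $\ell$. By \eqref{e:lg}, $g$ is the sum of an affine function and a multiple of $(x-x_1)^{-1}$. Therefore $1/M=C_1+C_2(x-x_1)^{-2}$ with $C_2\neq0$, and \eqref{e:g} holds between rational functions. If $C_1\neq0$, then $M$ has a simple complex pole at which $g$ is regular. If $C_1=0$, there is a real point at which $M=Q$ and $M'\neq0$. Both contradict the second identity in \eqref{e:g}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:quadratic}]
Consider a box in $\{q>0\}$, and the countable ring generated over $\mathbb Q$ by $x,r,\beta,n,y,z$ and all their partial derivatives in $(x,r,t)$. By Baire's theorem, there is a point $o$ that does not lie on the boundary of the zero set of any element of this ring. An element that vanishes at $o$ thus vanishes near $o$. The germs at $o$ of the quotients form a differential field $\KK$, which evaluation at $o$ embeds in $\R$. Any identity in $\KK$ holds on a neighborhood of $o$.

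Let $\Bbbk\subset\KK$ be the kernel of $\partial_x$. It is algebraically closed in $\KK$, and it contains $r$, $\beta$, and the coefficients of $Q$. Since $Q''\neq0$, we have $\beta\neq0$ and $M\neq0$ by \eqref{e:system}. By \eqref{e:ODE},
\begin{equation}\label{e:L}
L=L_0-Q''S/\beta\qquad\text{for some }L_0\in\Bbbk[x].
\end{equation}
We will study the field $\FF:=\Bbbk(x)(y,z,S)$. It is stable under $\partial_x$, since $S'=\beta M-R$ and
\begin{equation}\label{e:E}
E=\frac{\zeta\,(M'+ik)}{2M},\qquad M'=Q'-ny,\qquad k=S-nz,\qquad n=Q-M.
\end{equation}
As $S$ is a polynomial in $n,y,z,y',z'$, the field is also stable under $\partial_r$ by \eqref{e:zeta}.

\smallskip
\emph{Step 1: $\FF$ has transcendence degree at most one over $\Bbbk(x)$.}
We multiply \eqref{e:constraint} by $M$, and use \eqref{e:L} and \eqref{e:E}. The result is $Q'S^2+F_1S+F_0=0$, where
\begin{align*}
F_1&=Q''M^2/\beta-2Q'j+2RM,\\
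F_0&=Q'\big((Q')^2-2Q'ny+Q^2M-2QM^2\big)-L_0M^2-2Q''M(Q'-ny)-2RMj.
\end{align*}
These are polynomials in $(y,z)$ over $\Bbbk(x)$, with $\deg F_1=4$ and $\deg F_0\leq5$. It remains to exclude that $y$ and $z$ are algebraically independent over $\Bbbk(x)$, so assume they are.

The quadratic equation is then irreducible over $\Bbbk(x)(y,z)$. Indeed, a root would be a polynomial in $(y,z)$, and its constant term $S_0\in\Bbbk(x)\subset\R$ would satisfy $S_0^2+(Q')^2=0$. Consider the field of formal series of homogeneous rational functions of $(y,z)$ of decreasing degrees, and write $O_d$ for terms of degree at most $d$. In this field the equation has a root $-F_1/Q'+O_1$. By irreducibility, we can embed $\FF$ in it so that
\[
S=CM^2+2j+O_2,\qquad C:=-Q''/(\beta Q')\neq0.
\]
By \eqref{e:E}, $y'$ and $z'$ are $O_3$. The prime acts by the chain rule, and so it raises degrees by at most two. We have $(CM^2)'=2CM^2y+O_4$ and $2j'=2nE_2=-CM^2y+O_4$. Hence $S'=CM^2y+O_4$, which contradicts $S'=\beta M-R$.

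\smallskip
\emph{Step 2: if the transcendence degree is one, then \textup{(ii)} holds.}
In this case $\FF$ is a function field in one variable over $\Bbbk(x)$. The element $n$ is transcendental, for otherwise $y$, $z$, and $S$ would be algebraic. At any place of $\FF/\Bbbk(x)$, the completion has the form $\Bbbk_1((\pi))$ with $\Bbbk_1$ finite over $\Bbbk(x)$, and both derivations extend continuously to it. There are two kinds of places.

If $\ord\pi'\geq1$, the prime does not lower orders. Then $y=n'/n$ and $y'$ are regular. If $n$ had a pole, so would $z$, with $n\sim-z^2$ and
\[
S=2(yz'-zy')+(2M+n)z\sim z^3.
\]
By \eqref{e:L}, the term $ML$ in \eqref{e:constraint} would have the order of $z^5$, while all the other terms are $O(z^4)$. Therefore $n$, $j$, and $L$ are regular at such a place.

If $\ord\pi'\leq0$, the derivation $D:=(\pi')^{-1}\partial_x$ preserves $\Bbbk_1[[\pi]]$, and $D\pi=1$. The Taylor homomorphism $\sum_i(-\pi)^iD^i/i!$ maps $\Bbbk_1$ isomorphically onto the kernel $\Bbbk_2\supset\Bbbk$ of $\partial_x$, and the completion equals $\Bbbk_2((\pi))$. The dot preserves $\Bbbk_2$, since it commutes with $\partial_x$. Write $x=x_0+\xi$ with $x_0\in\Bbbk_2$ and $\ord\xi>0$. Then $x_0$ is transcendental over $\Bbbk$, being the image of $x$. Over the algebraic closure of $\Bbbk_2$ we can expand $\pi$ as a Puiseux series in $\xi$, and Lemma~\ref{l:poles} applies. If $n$ is regular, so are $j$ and $L$, by the equations for $j'$ and $L'$. Otherwise \eqref{e:pole1}--\eqref{e:pole3} hold.

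Being transcendental, $n$ has at least one pole. If the polynomial $\dot Q'$ were zero, then $P$ would have leading coefficient $18q^2$ and would vanish at the transcendental element $x_0$, which is impossible. We can thus define
\[
Z:=\frac{P}{2\dot Q'}\in\Bbbk(x),\qquad m:=\frac{L+2QQ'-2RZ}{Q''}\in\FF.
\]
At every pole of $n$ we have $\dot x_0=Z(x_0)$ and $m=4/\xi+O(\xi)$. By \eqref{e:pole1}, the elements
\[
\Phi:=n+\tfrac14m^2,\qquad j-Zn+(\beta-Z')m
\]
have no poles at all. They belong to the algebraic closure $\FF_0\subset\R$ of $\Bbbk(x)$ in $\FF$, which is stable under $\partial_x$. Moreover, $m'-n\in\Bbbk(x)$ by \eqref{e:ODE}.

Hence $n$, $n'$, and $j$ are polynomials over $\FF_0$ in the transcendental element $m$, and both $j-Zn$ and $n'+\frac12mn$ have degree at most one. Since $\Phi>0$, the polynomial $n=\Phi-\frac14m^2$ has two distinct real roots. The identity $(n')^2+j^2=n^2(Q-n)$ forces the real polynomials $n'$ and $j$ to vanish at both. Therefore $j=Zn$ and $n'=-\frac12mn$. The first equality gives $z=Z$ and $Z'=\beta$. The second one, compared with $n'=\Phi'-\frac12mm'$, gives $m'=n$, and so $y'=-\frac12m'=-\frac12n$.

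\smallskip
\emph{Step 3: if $\FF$ is algebraic over $\Bbbk(x)$, then \textup{(i)} or \textup{(iii)} holds.}
Derivations extend uniquely to algebraic extensions, so Lemma~\ref{l:poles} applies to every branch of $(y,z)$ at every $x_0\in\overline\Bbbk$. Thus $\overline\Bbbk\FF/\overline\Bbbk(x)$ is unramified at all finite points, and it is trivial by the Riemann--Hurwitz formula. As $\Bbbk$ is algebraically closed in $\FF$, we get $\FF=\Bbbk(x)$.

We can now view $n,y,z$ as real rational functions. The function $n$ has no real zero, since there $y$ would have a pole while $y^2\leq Q-n$. It is positive somewhere and would tend to $-\infty$ at a real pole, so it has no real poles either. Therefore $0<n\leq Q$ and $z^2\leq Q$ on $\R$. By \eqref{e:pole1},
\[
n=n_\infty-\sum_i\frac4{(x-x_i)^2},
\]
where $n_\infty$ is a polynomial of degree $0$ or $2$ with positive leading coefficient, and the poles $x_i$ come in conjugate pairs. If $z$ is unbounded, we obtain (iii).

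Assume that $z=z_0+z_{-1}/x+\cdots$ is bounded at infinity. Then $Q=n_\infty+z_0^2$, and (i) will follow once we show that $n$ has no poles. Write $n_\infty=q(x^2+q_1x+q_0)$. The expansion of \eqref{e:system} at infinity gives
\[
\dot z_0=\dot z_{-1}=0,\qquad \dot q=-\beta q,\qquad \dot q_1=-2z_0,\qquad \dot q_0=-z_0q_1-z_{-1}.
\]
The element $H:=1/q$ satisfies $\dot H=\beta H$ and $\ddot H=(\beta^2+\dot\beta)H=-2$. Hence, if $\Bbbk_0$ is the kernel of the dot in $\overline\Bbbk$, then $\beta$ and the coefficients of $Q$ lie in $\Bbbk_0(r)$, and $H=-r^2+O(r)$.

We claim that every pole $x_i$ is algebraic over $\Bbbk_0(r)$. Otherwise, by \eqref{e:pole3}, the rational function $Z=P/(2\dot Q')$ satisfies $\dot Z+ZZ'+\frac12\beta Z+\frac34Q'=0$ identically. The leading terms of $P$ and $2\dot Q'$ are $16q^2x^2$ and $-4\beta qx$, so that $Z\sim-4x/\dot H$. The leading term of the identity then gives $\dot H^2=16H$, which is incompatible with $\ddot H=-2$.

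If $n$ had poles, the difference $d\neq0$ of two of them would be an algebraic function of $r$. By \eqref{e:pole3}, it would solve
\[
H\ddot d+\tfrac12\dot H\dot d+\tfrac32d=0 .
\]
Its leading exponent $\nu\in\mathbb Q$ at $r=\infty$ would then satisfy $\nu^2=3/2$, which is absurd.
\end{proof}

\section{Localizable flows}\label{s:localizable}

We return to the notation of Section~\ref{ss:PDE}, without rescaling.

\subsection{Symmetric flows}
The next lemma follows the strategy by which \cite{BMV} rules out the inverse curvature flow of properly embedded open curves: we integrate the evolution of the curvature in time and over a long arc.

\begin{Lemma}\label{l:beta}
On any open set where $q\equiv0$, we have $\beta\equiv0$.
\end{Lemma}

\begin{proof}
By Proposition~\ref{p:convex}, $Q'\equiv0$. Assume that $\beta\neq0$ on a box, on which we may suppose that either $y\equiv0$ or $y\neq0$. We first extend $n,y,z$ analytically to all $s\in\R$, so that $n$, $1/n$, $y$, and $z$ remain bounded as $s\to+\infty$, locally uniformly in $(a,t)$.

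If $y\equiv0$, then $n$ and $z$ do not depend on $s$, and this is clear. If $y\neq0$, we solve the ODE given by \eqref{e:V} and $n'=ny$. It preserves $y^2+z^2+n$ and the sign of $n$, so its solutions are global and $n,y,z$ are bounded. It also implies $(n(V-2z))'=\beta n$. Hence
\[
\big(\log|n(V-2z)|\big)'=\frac{\beta}{V-2z}=\frac1s+O(s^{-2}),
\]
and $n$ is bounded away from zero.

We extend $b$ and $f$ as affine functions, and $\alpha$ by $\alpha'=-cz/n$. Then $f$, $\alpha$, and $v=z-b$ are $O(s)$. Equations \eqref{e:PDE}, \eqref{e:DaRios}, and \eqref{e:Wn} give
\[
n_t=(fn-\alpha nv-cy)'+\tfrac12c\,(n+Q-b^2),
\]
which holds for all $s$ by analyticity. We integrate over $s\in[0,\ell]$ and over a compact interval of values of $t$. As $\ell\to+\infty$, the integral of $cb^2$ grows like $\ell^3$, because $b'=\beta\neq0$. All the other terms are $O(\ell^2)$, a contradiction.
\end{proof}

\begin{Prop}\label{p:symmetric}
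If $q\equiv0$ on a connected open set $U\subset\reg(p)$, then the flow is axisymmetric or helical on $U$, and $|u|$ is locally a function of $p$.
\end{Prop}

\begin{proof}
By Lemmas~\ref{l:beta} and~\ref{l:Q}, $c$ and $b$ are locally functions of $t$. We will construct vector fields $K$ that commute with $T,Y,W$ and annihilate $n$ and $t$. Such a field commutes with the orthonormal frame $(T,N,B)$. Hence it is locally the restriction of a unique Killing field of $\R^3$, and it preserves the flow.

Assume first that $y\equiv0$. Then $n'=z'=v'=0$, and by \eqref{e:DaRios} the functions $n,v,z,A$ depend locally only on $t$. For $K=\phi_1(t)T+\phi_2(t)Y$, the condition $[K,W]=0$ is a linear ODE for $(\phi_1,\phi_2)$. We obtain a two-dimensional space of Killing fields, which is locally constant and thus the same on all of $U$. It cannot consist of translations only, since the isobaric surfaces have normal curvature $\kappa>0$ in the direction $T$.

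Assume now that $y\not\equiv0$. On $\{y\neq0\}$ we take $V$ from Proposition~\ref{p:constant}, and set
\[
\lambda:=\tfrac12V-b,\qquad J:=Y+\lambda T.
\]
Since $\lambda'=0$, we have $[J,T]=0$. Equations \eqref{e:DaRios} and \eqref{e:V} give $Jn=Jz=0$. Therefore $Jy=JQ=0$, and $J\lambda=0$ by the second equation in \eqref{e:V}. So $\lambda$ and $Q$ are locally functions of $t$. By Lemma~\ref{l:evolution} and \eqref{e:V},
\begin{equation}\label{e:wave}
nA=\tfrac32n+\lambda z,\qquad Wn=2n+\lambda z+\tfrac12(Q-b^2).
\end{equation}
The first identity implies $[J,W]=-\frac32J+(\frac12\lambda-b-W\lambda)T$, and the second one implies $[J,W]n=0$. As $n'\neq0$, we conclude that
\begin{equation}\label{e:lambda}
W\lambda=\tfrac12\lambda-b,\qquad [J,W]=-\tfrac32J.
\end{equation}

The set $\{y\neq0\}$ is dense in the open set $U_1:=\{(y,y')\neq0\}\subset U$. Since $2(nz)'=Vn'$ and $2(nz)''=Vn''$, the function $V$ extends smoothly to $U_1$, and all the above identities hold there. We claim that $U_1=U$. Consider a smooth path $[0,1]\to U$ that maps $[0,1)$ into $U_1$. By \eqref{e:lambda}, $\lambda$ is bounded along it. We have $Y=-\lambda T$ on $y$ and $y'$, and \eqref{e:brackets} gives
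\[
Wy=(Wn/n)'+(1+\lambda z/n)y,\qquad W(y')=(Wy)'+(1+\lambda z/n)y'.
\]
By \eqref{e:V} and \eqref{e:wave}, the derivatives of $(y,y')$ along $T,Y,W$ are thus linear in $(y,y')$, with coefficients that are bounded along the path. By Gr\"onwall's lemma the path ends in $U_1$, which proves the claim.

Near any point of $U$, we now set $K:=\phi(t)J$, where $\phi\neq0$ solves $W\phi=-\frac32\phi$. It has the required properties by \eqref{e:lambda}. It is unique up to a constant factor, so a single Killing field works on all of $U$. It is not a translation, since $|K|^2=\phi^2(n+\lambda^2)$ is not constant.
\end{proof}

\subsection{Ruled flows}
The evolution across the isobaric surfaces eliminates two of the alternatives in Proposition~\ref{p:quadratic}.

\begin{Lemma}\label{l:normal_form}
On $\{q>0\}$ there are smooth functions $\xi,\delta,\eta$, with $\xi'=1$, $\delta'=\eta'=0$, and $M\delta^2=1$, such that
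\begin{equation}\label{e:normal_form}
n=q(\xi^2+\delta^2),\qquad z=\frac{\xi^2-\delta^2}{\delta(\xi^2+\delta^2)},\qquad v=\eta-\beta\xi-\frac{2\delta}{\xi^2+\delta^2}.
\end{equation}
\end{Lemma}

\begin{proof}
Suppose that case (ii) of Proposition~\ref{p:quadratic} holds on a box. Then $\Phi:=y^2+n$ does not depend on $s$, and $q=\beta^2$. Since $2h+n=\frac12(\Phi-v^2)$, we have $v_a=0$, so $Wv=v_t/c$ does not depend on $s$ either. We multiply \eqref{e:Wv} by $n=\Phi-y^2$, and find that $2\beta y$ is a polynomial in $s$ and $y^2$. But $y'=\frac12(y^2-\Phi)<0$, so $y$ is a hyperbolic tangent, which is transcendental over $\R(s)$. Hence $\beta=0$, contrary to $q>0$.

Suppose that case (iii) holds. We continue $\alpha$ analytically to large real $s$. The identities
\begin{equation}\label{e:time}
n_t-fn'=\alpha n_a+c\,Wn,\qquad v_t-fv'=\alpha v_a+c\,Wv
\end{equation}
persist, with $Wn$ and $Wv$ given by \eqref{e:Wn} and \eqref{e:Wv}. Every function in them other than $\alpha$ is rational in $s$.

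If $n\sim n_2s^2$, then $\alpha\sim-(cz_1/n_2)\log s$ is not rational, and so $n_a=v_a=0$. By \eqref{e:DaRios}, the first equality gives $v=O(s^{-2})$, and then $v_a\sim2n_2s$, a contradiction.

If $n=n_0+O(s^{-2})$, then $\alpha\sim-cz_1s^2/(2n_0)$. Write $v=v_1s+v_0+O(1/s)$. In the second equation of \eqref{e:time}, the left-hand side is $O(s)$, and the right-hand side is $cz_1v_1^2s^3/n_0+O(s^2)$. Therefore $v_1\equiv0$ and $\beta=z_1\neq0$. Now $n_a$ and $v_a$ are $O(s^{-2})$ by \eqref{e:DaRios}, and \eqref{e:time} shows that $Wn$ and $Wv$ are bounded. This is impossible, since
\[
Wn=2\beta v_0s+O(1),\qquad Wv=\Big(\frac{v_0^2}{2n_0}-2\Big)\beta s+O(1).
\]

Hence $M'=0$ on a dense subset of $\{q>0\}$, and so on all of it. On each streamline, $n=Q-M$ is then a quadratic polynomial, and $M>0$ since $y\not\equiv0$. The function $nz$ is a polynomial too, as $(nz)'=(bn)'-n_a$. We have
\[
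(nz)^2=(\sqrt M\,n-n')(\sqrt M\,n+n').
\]
The right-hand side would be negative near a real zero of $n$. Therefore $n=q(\xi^2+\delta^2)$, with $\xi:=n'/n''$ and $\delta\neq0$. The two quadratic factors are coprime, so each has a double root. This means that $M\delta^2=1$ and $nz=\pm q(\xi^2-\delta^2)/\delta$. We fix the sign of $\delta$ by $(nz)''=2q/\delta$. The formula for $v=z-b$ follows from $b'=\beta$.
\end{proof}

On $\{q>0\}$ we consider the map
\[
\mathcal I:=(q,\delta,\beta,\eta,\xi).
\]
By \eqref{e:normal_form}, it determines $n,v,z,b$ and all their derivatives in $s$. Conversely, it can be computed from the curvature and the torsion of the streamlines:
\begin{equation}\label{e:jets}
\begin{gathered}
n''=2q,\qquad n'=2q\xi,\qquad (nv)'''=-6q\beta,\\
(nv)''=2q(\eta-3\beta\xi),\qquad 2q\delta=n(\eta-\beta\xi-v).
\end{gathered}
\end{equation}

\begin{Lemma}\label{l:uniqueness}
Suppose that two localizable flows have the same value of $\mathcal I$ at two points. Then, up to a rigid motion, they are equivalent near these points.
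\end{Lemma}

\begin{proof}
This is Cartan's moving frame argument. By \eqref{e:jets}, Lemma~\ref{l:evolution}, and \eqref{e:brackets}, the derivatives of $\mathcal I$ along $T,N,B$ are smooth functions of $\mathcal I$ that do not depend on the flow. By the proof of Lemma~\ref{l:evolution}, the same holds for the components of the covariant derivatives of the frame. Along a curve whose velocity has constant components in the frame, the position, the frame, and $\mathcal I$ thus solve an ODE that is the same for both flows. Such curves fill a neighborhood of their starting point. After the rigid motion that matches the two points and their frames, the two flows therefore have the same field $T$. So $\tilde u=\chi u$ with $\chi>0$ and $\chi'=0$, and $d\tilde p=\chi^2dp$. Hence $\chi$ is locally a function of $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ruled}]
We set $G:=\sigma e_1+\mu e_3$ and $w:=w_1e_1+w_2e_2+w_3e_3$. Then $\partial_\sigma e_i=G\times e_i$ and $\partial_\sigma G=e_1$, so that
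\[
\partial_\sigma X=w,\qquad \partial_{w_1}X=G,\qquad \partial_{w_2}X=e_1/\mu,\qquad \partial_\sigma^2X=G\times w.
\]
The Jacobian determinant of $X$ is $\langle w,G\times e_1\rangle/\mu=w_2$. It does not depend on $\sigma$, and so $\diver u=0$. The acceleration $G\times w$ has inner products $0$, $0$, $-w_2$ with the three coordinate vectors, and so it equals $-\nabla p$. As $p$ does not depend on $\sigma$, the flow is localizable.

The streamlines are the $\sigma$-lines, with arclength $s=|w|\sigma$. The usual formulas for curvature and torsion give
\[
n=\frac{|G\times w|^2}{|w|^4},\qquad v=\frac{2\langle G,w\rangle}{|w|^2}+\frac{2\mu w_2}{|G\times w|^2}.
\]
Along a full $\sigma$-line, $Q\geq n$ is unbounded, so $q>0$ by Proposition~\ref{p:convex}. With $\varrho:=w_2^2+w_3^2$, a comparison with \eqref{e:normal_form} yields
\begin{equation}\label{e:model}
\begin{gathered}
q=\frac{\varrho}{|w|^6},\qquad \beta=-\frac{2w_1}{|w|^3},\qquad \delta=-\frac{\mu w_2|w|^2}{\varrho},\\
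\eta=\frac{2\mu w_3}{\varrho},\qquad \xi=|w|\Big(\sigma-\frac{\mu w_1w_3}{\varrho}\Big).
\end{gathered}
\end{equation}
These formulas define a diffeomorphism from the set of $(\mu,w_3,\sigma,w_1,w_2)$ with $\mu>0$ and $w_2\neq0$ onto the set of $\mathcal I$ with $q>0$ and $\delta\neq0$. Indeed, $\beta^2+4q=4|w|^{-4}$, so $(q,\beta)$ corresponds to $(\varrho,w_1)$. Next, $(\delta,\eta)$ gives $(\mu w_2,\mu w_3)$, and hence $\mu,w_2,w_3$. Finally, $\xi$ gives $\sigma$.

In particular, $\mathcal I$ is injective on any ruled flow. By \eqref{e:jets}, it is constant along the orbits of any Killing field that commutes with $T$. Such a field must therefore vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:classification}]
Let $U$ be the connected open set. If $q\equiv0$, Proposition~\ref{p:symmetric} gives (i). Near any point where $q>0$, the flow is equivalent to a ruled one up to a rigid motion, by Lemma~\ref{l:uniqueness} and the surjectivity of \eqref{e:model}. The end of the previous proof shows that (i) and (ii) exclude each other. It remains to prove that a connected component $U_1$ of $\{q>0\}$ is all of $U$.

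The parameters $(\mu,w_3)$ determined by $\mathcal I$ are locally constant on $U_1$, and hence constant. By \eqref{e:model}, either $\eta\equiv0$ or $|\eta|\leq2\mu/|w_3|$ on $U_1$. The function $\gamma:=\xi/(\delta n)$ satisfies $\gamma'=-z/n$, so that $\alpha_0:=\alpha-c\gamma$ does not depend on $s$, and
\[
W_0:=W+\gamma Y=c^{-1}(\partial_t-f\partial_s-\alpha_0\partial_a).
\]
We apply both expressions of $W_0$ to the rational functions $n$ and $v$, using \eqref{e:Wn} and \eqref{e:Wv}. The leading terms as $s\to\infty$ give $W_0q-2q=2q-\frac12\beta^2$ and $\beta-W_0\beta=-2\beta$. Moreover, $q_a=3\beta q$ by \eqref{e:DaRios}, and $\beta_a=\beta^2-2q$. Therefore
\begin{equation}\label{e:Wq}
Wq=(4-3\beta\gamma)q-\tfrac12\beta^2,\qquad d\log(\beta^2+4q)=2\beta\,Y^*+(4-2\beta\gamma)\,W^*,
\end{equation}
where $(T^*,Y^*,W^*)$ is the coframe dual to $(T,Y,W)$.

If $U_1\neq U$, there is a smooth path in $U$ that stays in $U_1$ except for its endpoint, where $q=0$. Since $\delta^{-2}=M$ and $\eta$ is bounded, the function
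\[
\beta\gamma=\frac{b+\eta-\delta^{-1}}{\delta n}
\]
is bounded along the path. The second equation in \eqref{e:Wq} shows that $\beta\neq0$ at the endpoint, and the first one then gives $Wq\neq0$ there. This is impossible at a zero of the non-negative function $q$.
\end{proof}

\subsection{Global flows}
As for the level orbits of \cite{BMV}, the streamlines cannot leave the regular set of the potential.

\begin{Lemma}\label{l:invariant}
A streamline of a localizable flow that meets $\reg(p)$ is contained in $\reg(p)$.
\end{Lemma}

\begin{proof}
On a maximal arc contained in $\reg(p)$ we have $|(\log n)'|\leq\sqrt Q$, where $Q$ is a polynomial in the arclength. Hence $|\nabla p|=|u|^2\sqrt n$ cannot tend to zero in finite time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:global}]
(i) The particles have constant speed, so the flow of $u$ is complete. It preserves the volume and the sets $\{|u|>\epsilon\}$, which have finite measure. By Poincar\'e's recurrence theorem, recurrent points are dense in $\{u\neq0\}$. By Lemma~\ref{l:invariant}, a particle starting at a critical point of $p$ moves with constant velocity. Therefore these recurrent points lie in $\reg(p)$, and $u$ vanishes outside the closure of $\reg(p)$.

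Along a streamline, $b$ is affine with slope $\beta$, so $\beta$ vanishes at the recurrent points (a similar argument is used for closed streamlines in \cite{PS}). Thus $\beta\equiv0$, and $q\equiv0$ by Lemma~\ref{l:Q}. On each connected component $U$ of $\reg(p)$, Proposition~\ref{p:symmetric} provides a Killing field $K\neq0$ preserving the flow. Since $|\nabla p|$ is constant along its orbits in $U$, these cannot leave $U$. If $K$ did not generate rotations, it would carry a small ball in $U$ to infinitely many disjoint balls, all with the same positive energy. This contradicts $u\in L^2$.

(ii) The streamlines through $\Sigma$ stay in $\Sigma$ for all times. They cannot be straight lines, so $\Sigma\subset\reg(p)$ by Lemma~\ref{l:invariant}. Let $U$ be the connected component of $\reg(p)$ containing $\Sigma$. By the proof of Theorem~\ref{t:classification}, either $q>0$ on $U$ or $q\equiv0$ on $U$. In the first case, $n$ would be unbounded on $\Sigma$ by \eqref{e:normal_form}. Hence Proposition~\ref{p:symmetric} provides a Killing field $K\neq0$ preserving the flow on $U$. It preserves the Bernoulli function, so its orbits through $\Sigma$ stay in $\Sigma$. A non-zero Killing field of $\R^3$ with a bounded orbit generates rotations.
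\end{proof}

\end{document}
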